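\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ubd}{\overline{\dim}_B}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{thm}{Theorem}

\begin{document}
\title[Furstenberg's transversality in every dimension]{Furstenberg's transversality for graph directed sets in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shmerkin and Wu proved that closed subsets of the circle which are invariant under multiplication by two multiplicatively independent integers meet in no more than the expected dimension. In $\R^d$ this fails, because both sets may be large along a common linear subspace. We prove that subspaces are the only obstruction. For compact sets $X,Y\subset\R^d$ given by digit restrictions in independent bases, we compute the supremum of the dimensions of $X\cap(tY+v)$ exactly, in terms of the slices of $X$ and $Y$. The result covers closed invariant subsets of tori, compact sets recognized by B\"uchi automata in Pisot bases, and graph directed systems of homotheties with a common real ratio and the open set condition. We also find the dimension of the convolution of two ergodic measures in independent bases, which extends a theorem of Hochman and Shmerkin to $\R^d$. Among the consequences are quantitative forms of Cobham's theorem in $\R^d$ and in $\N^d$.
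\end{abstract}

\maketitle

\section{Introduction}

Two reals $\beta,\gamma>1$ are \emph{multiplicatively independent} if $\log\beta/\log\gamma$ is irrational. By a theorem of Cobham~\cite{Co}, only ultimately periodic sets of integers are recognized by finite automata in two independent bases. Fractals obey a similar rule, as was found by Feng and Wang~\cite{FW} and by Adamczewski and Bell~\cite{AB} on the line. Charlier, Leroy and Rigo~\cite{CLR} connected the $p$-self-similar sets of~\cite{AB} with graph directed iterated function systems (GDIFS) and with B\"uchi automata. Using the work of Boigelot \emph{et al.}~\cite{BBL}, they settled the question in every dimension.

\begin{thm}[Charlier, Leroy and Rigo~\cite{CLR}; Chan and Hare~\cite{CH}]
Let $p,q\ge2$ be multiplicatively independent integers. The compact subsets of $[0,1]^d$ that are self-similar in both bases are the finite unions of rational polyhedra.
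\end{thm}

This tells us when a set described in base $p$ can be \emph{equal} to a set described in base $q$. Furstenberg~\cite{F70} asked a finer question: how much can two such sets have in common? On the line, his conjectures about intersections and sums are now theorems. We write $T_p$ for multiplication by $p$ modulo $1$, and $\dim_H$, $\ubd$ for Hausdorff and upper box dimension. In both statements, $p$ and $q$ are independent.

\begin{thm}[Shmerkin~\cite{Sh}; Wu~\cite{Wu}]
Let $X,Y\subset[0,1]$ be closed and invariant under $T_p$ and $T_q$ respectively. For all $t\neq0$ and $v\in\R$,
\[
\ubd\big(X\cap(tY+v)\big)\le\max\{0,\dim_HX+\dim_HY-1\}.
\]
\end{thm}

\begin{thm}[Hochman and Shmerkin~\cite{HS}]
If $\mu$ and $\nu$ are ergodic measures on the circle for $T_p$ and $T_q$ respectively, then $\dim(\mu*\nu)=\min\{1,\dim\mu+\dim\nu\}$.
\end{thm}

Both statements become false if $1$ is simply replaced with $d$: two sets in the plane may lie on the same line, or merely have large slices in a common direction. The results beyond the line that we know of rely on additional structure. Rotations that remove the special directions are used in~\cite{HS}. Algom~\cite{Al} bounds intersections of Bedford--McMullen carpets through their fibration over an axis. Closest to our subject, Corso and Shmerkin~\cite{CS} extend the $L^q$ method of~\cite{Sh} to measures in $\R^d$ that are not saturated along lines, and they deduce slicing estimates for products of invariant subsets of the circle. In another direction, unequal contraction ratios are studied in~\cite{AHW,SU}.

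In this paper we give the answer in $\R^d$, with no assumption of rotation, product structure or non-saturation. We work with \emph{$\beta$-sets} and \emph{$\beta$-measures} (Definition~\ref{def:beta}). These include all closed $T_p$-invariant sets and all $T_p$-ergodic measures on the $d$-torus, with $\beta=p$. For a linear subspace $V\subset\R^d$, put
\[
s_X(V)=\sup_{a\in\R^d}\dim_H\big(X\cap(V+a)\big),\qquad
\Phi(X,Y)=\sup_V\big(s_X(V)+s_Y(V)-\dim V\big).
\]
We let $P_V$ be the orthogonal projection with \emph{kernel} $V$. The empty set has dimension $0$.

\begin{theorem}\label{thm:sets}
Let $\beta,\gamma>1$ be multiplicatively independent reals. Let $X\subset\R^d$ be a $\beta$-set and $Y\subset\R^d$ a $\gamma$-set. Then
\[
\sup_{t>0,\ v\in\R^d}\dim_H\big(X\cap(tY+v)\big)
=\sup_{t>0,\ v\in\R^d}\ubd\big(X\cap(tY+v)\big)=\Phi(X,Y),
\]
and the supremum defining $\Phi(X,Y)$ is attained.
\end{theorem}

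\begin{theorem}\label{thm:measures}
Let $\beta,\gamma>1$ be multiplicatively independent reals. Let $\mu$ be a $\beta$-measure and $\nu$ a $\gamma$-measure on $\R^d$. Then $\mu*\nu$ is exact dimensional, and
\[
\dim(\mu*\nu)=\min_V\big(\dim V+\dim P_V\mu+\dim P_V\nu\big).
\]
\end{theorem}

For $d=1$ the only subspaces are $\{0\}$ and $\R$, and one recovers the two theorems quoted above. In general, all intermediate subspaces may intervene. Theorem~\ref{thm:sets} applies to the sets studied in~\cite{CLR}, for any two independent Pisot bases, and it has counterparts for smooth images and for sets of integer vectors. Here is a concrete case. The number of binomial coefficients in the first $R$ rows of Pascal's triangle that are coprime to $6$ is at most
\[
R^{\frac{\log3}{\log2}+\frac{\log6}{\log3}-2+o(1)}=R^{1.215\ldots+o(1)}.
\]
This is the exponent that one would predict if divisibility by $2$ and by $3$ were independent.

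Let us indicate the method and its sources. Following Furstenberg~\cite{F70}, we magnify a large intersection to obtain a stationary random one, in which the slope $t$ is driven by an irrational rotation. Since a rotation has zero entropy, the slope is nearly independent of the position. This idea is due to Wu~\cite{Wu}, and our use of it is close to that of Austin~\cite{Au}. On its own it gains one dimension, because $t$ is a single parameter. The new ingredient is Theorem~\ref{thm:span}, by which this one parameter gains $\dim V$ dimensions when the intersection spans $V$. An extremal choice of $V$ then makes the spanning hypothesis automatic. The idea of saturation along a subspace comes from Hochman~\cite{Ho}, but we do not use any inverse theorem.

Section~\ref{sec:def} contains the definitions and some standard tools. Section~\ref{sec:span} is devoted to the entropy inequality, and Section~\ref{sec:dyn} to the dynamical argument. Theorems~\ref{thm:sets} and~\ref{thm:measures} are deduced in Section~\ref{sec:main}, together with their consequences.

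\section{$\beta$-sets, slices and entropy}\label{sec:def}

\subsection{$\beta$-sets and $\beta$-measures}

Let $\beta>1$, let $D\subset\R^d$ be a finite set of digits, and let $S$ be the shift on infinite words over $D$. For $\omega=\omega_1\omega_2\cdots$ we put
\[
x(\omega)=\sum_{i\ge1}\omega_i\beta^{-i},\qquad x_n(\omega)=\sum_{i=1}^n\omega_i\beta^{-i},
\]
so that
\begin{equation}\label{eq:shift}
x(\omega)=x_n(\omega)+\beta^{-n}x(S^n\omega).
\end{equation}

\begin{definition}\label{def:beta}
Let $\Omega$ be a nonempty closed set of infinite words over $D$ with $S\Omega\subset\Omega$. Assume the following \emph{separation property}: there is $C$ such that, for every $n\ge0$, each ball of radius $\beta^{-n}$ contains at most $C$ distinct points $x_n(\omega)$ with $\omega\in\Omega$. Then $x(\Omega)$ is called a \emph{$\beta$-set}. The image under $x$ of an ergodic $S$-invariant probability measure on $\Omega$ is called a \emph{$\beta$-measure}.
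\end{definition}

Both classes are preserved by invertible linear maps.

\begin{example}
If $\beta$ is a Pisot number and $D\subset\Z^d$, the separation property always holds. Indeed, the nonzero values at $\beta$ of integer polynomials with bounded coefficients are bounded away from $0$~\cite{Ga}. In particular, the lift to $[0,1]^d$ of a nonempty closed $T_p$-invariant subset of the torus is a $p$-set, and a $T_p$-ergodic measure, viewed on $[0,1)^d$, is a $p$-measure.
\end{example}

\begin{example}\label{ex:gdifs}
Consider a GDIFS whose maps are $x\mapsto(x+a)/\beta$ with $a\in D$, and let $\Omega$ be the set of labels of its infinite paths. Then $x(\Omega)$ is the union of the components of the attractor. The separation property holds in the Pisot case just described. It also holds for any $\beta$ and $D$ under the open set condition, by comparing volumes. Ratios that are different powers of $1/\beta$ are reduced to this case by subdividing edges.
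\end{example}

\begin{remark}\label{rem:rec}
Let $K$ be a union of some of the components in Example~\ref{ex:gdifs}, and discard the vertices that cannot be reached from those of $K$. Then $K\subset x(\Omega)$, and each remaining component has a homothetic copy inside $K$. So Theorem~\ref{thm:sets} holds for $K$ as well as for $x(\Omega)$. By~\cite[Section~5]{CLR}, this covers the $p$-self-similar sets and, up to a homothety, every nonempty compact set recognized by a B\"uchi automaton in a Pisot base.
\end{remark}

\subsection{Zooms and slices}

Let $E_i\subset\R^d$ be nonempty compact sets, $c_i\in\R^d$ and $0<r_i\le1$. If the sets $(E_i-c_i)/r_i$ converge in the Hausdorff metric to a compact set $K$, we call $K$ a \emph{zoom} of $(E_i)$ at scales $r_i$.

\begin{lemma}\label{lem:zoom}
Let $X$ be a $\beta$-set and let $K$ be a zoom of $(E_i)$ at scales $r_i$. If each $E_i$ lies within distance $o(r_i)$ of some translate of $X$, then $K$ is covered by finitely many translates of $\lambda X$, for some $\lambda>0$.
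\end{lemma}

\begin{proof}
Choose $n$ with $\beta^{-n}\le r_i<\beta^{-n+1}$. By~\eqref{eq:shift} and the separation property, the part of $X$ in a ball of radius $O(r_i)$ is covered by a bounded number of translates of $\beta^{-n}X$. Rescale, and pass to a subsequence along which $\beta^{-n}/r_i$ and the rescaled translations converge.
\end{proof}

The next lemma is a form of Furstenberg's construction of microsets~\cite{F08}; see also~\cite{BP}.

\begin{lemma}\label{lem:furst}
Let $0<s'<s$ and $\delta_i\to0$. Let $E_i$ be $\delta_i$-separated subsets of a fixed ball, with $\#E_i\ge\delta_i^{-s}$. Along a subsequence, suitable subsets of the $E_i$ have a zoom $K$ with $\dim_HK\ge s'$, at scales $r_i$ such that $r_i\to0$ and $\delta_i/r_i\to0$.
\end{lemma}

\begin{proof}
Let $2^{-N}\le\delta_i<2^{-N+1}$ and let $\rho$ be the uniform measure on $E_i$. Among the dyadic cubes $Q$ of side $2^{-j}$ with $\sqrt N\le j\le N$, choose one that maximizes $2^{s'j}\rho(Q)$. Comparison with the heaviest cube of the first admissible level shows that the maximum is at least a constant times $2^{-d\sqrt N}$. On the other hand $\rho(Q)=O(2^{d(N-j)-sN})$. Hence $d(N-j)\ge(s-s')N-d\sqrt N-O(1)$, so $N-j\to\infty$.

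Normalize $\rho|_Q$ and rescale it to the unit cube. By maximality, the resulting measure gives mass at most $2^{-s'l}$ to each dyadic cube of side $2^{-l}$ with $l\le N-j$. Along a subsequence these measures converge weakly and their supports converge to a set $K$. The limit measure is carried by $K$ and gives mass $O(r^{s'})$ to balls of radius $r$.
\end{proof}

\begin{lemma}\label{lem:slices}
Let $X$ be a $\beta$-set, $V$ a subspace and $C>0$.
\begin{enumerate}
\item A $\delta$-separated subset of $X$ that lies within $C\delta$ of a translate of $V$ has at most $\delta^{-s_X(V)-o(1)}$ points as $\delta\to0$, uniformly in the translate.
\item If $s_X(V)=\dim V$, then $X$ contains a nonempty relatively open subset of a translate of $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, Lemma~\ref{lem:furst} gives a zoom $K$ with $\dim_HK>s_X(V)$ that lies in a translate of $V$. This contradicts Lemma~\ref{lem:zoom}.

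For (2), assume $V\ne\{0\}$ and that $X$ contains no such subset. Then there is $\eta>0$ such that, in every translate of $V$, each ball of radius $r\le1$ contains a ball of radius $\eta r$ that misses $X$. Otherwise, Lemma~\ref{lem:zoom} would cover a ball of a translate of $V$ by finitely many translates of $\lambda X$, contrary to Baire's theorem. The slices of $X$ are therefore uniformly porous, which gives $s_X(V)<\dim V$.
\end{proof}

\subsection{Entropy}

Logarithms are in base $2$ unless another base is shown. We write $H$ for Shannon entropy and $I$ for mutual information. For a random vector $U$, we let $[U]_N$ be the half-open dyadic cube of side $2^{-N}$ that contains $U$. If $U'$ determines a discrete variable $U$ up to $C$ possible values, then $H(U\mid U')\le\log C$. We use freely the chain rule, the fact that conditioning reduces entropy, and the inequality
\begin{equation}\label{eq:triangle}
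H(U\mid U'')\le H(U\mid U')+H(U'\mid U'').
\end{equation}
Recall also that $H(U\mid U')$ is a concave function of the joint law of $U$ and $U'$.

A measure $\mu$ is \emph{exact dimensional} if $\log\mu(B(x,r))/\log r$ converges $\mu$-almost everywhere to a constant $\dim\mu$ as $r\to0$.

\begin{fact}\label{fact:exact}
\begin{enumerate}
\item \textup{(Feng and Hu~\cite{FH})} The image of an ergodic measure under the coding map of a finite system of contracting similarities is exact dimensional, whatever the overlaps. In particular, so is $P_V\mu$ for every $\beta$-measure $\mu$ and every subspace $V$.
\item \textup{(See~\cite{FLR})} If $U$ is bounded and its law is absolutely continuous with respect to an exact dimensional measure $\mu$, then $H([U]_N)/N\to\dim\mu$.
\end{enumerate}
\end{fact}

\section{If the fibers span a subspace, the projections fill it}\label{sec:span}

This section involves no dynamics. We consider the projections $(x,y)\mapsto x-ty$ of $\R^d\times\R^d$, where the slope $t$ is random.

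\begin{theorem}\label{thm:span}
Let $V\subset\R^d$ be a subspace of dimension $k\ge1$. Let $t$ be a bounded real random variable with a bounded density, and let $z^i=(x^i,y^i)$, $0\le i\le k$, be bounded random vectors in $\R^d\times\R^d$. Assume that
\begin{enumerate}
\item[(a)] the vector $u=x^i-ty^i$ does not depend on $i$;
\item[(b)] the vectors $w_i=y^0-y^i$, $1\le i\le k$, almost surely form a basis of $V$;
\item[(c)] $I([t]_N;[z^i]_N)=o(N)$ for each $i$.
\end{enumerate}
Put $Z_N=([P_Vx^0]_N,[P_Vy^0]_N)$. Then
\[
\limsup_{N\to\infty}\frac1N\,H\big([u]_N\mid[t]_N,Z_N\big)\ge k.
\]
\end{theorem}

The smooth model is a familiar computation in the spirit of Terracini's lemma. If two points of a manifold have the same image, then varying the slope separates their images in the direction $w_i$. So $w_i$ is tangent to the image. In the proof, each block of binary digits of $t$ is used $k$ times, once for each direction.

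We fix some notation. Let $\kappa>0$ and let $G$ be the event $|\det(w_1,\dots,w_k)|\ge\kappa$, the determinant being computed in an orthonormal basis of $V$. Let $m$ be a large integer and put
\[
\xi=([y^0]_m,\dots,[y^k]_m,\mathbf 1_G),\qquad\text{so that }H(\xi)=O(m).
\]
There are vectors $\hat w_i\in V$, depending only on $\xi$, with $|\hat w_i-w_i|=O(2^{-m})$. We take $m$ so large that $|\det(\hat w_1,\dots,\hat w_k)|\ge\kappa/2$ on $G$.

Let $N$ be a multiple of $m$. The letter $j$ denotes a multiple of $m$ in $[0,N)$, and $j'=j+m$. Implied constants may depend on $\kappa$ and on the random variables of the statement, but not on $j$, $m$ or $N$. For any integer $l$, let $t_l$ be the left endpoint of $[t]_l$ and let $u_l=x^0-t_ly^0$. We set
\begin{align*}
a_l&=H\big([u_l]_l\mid t_l,Z_N,\xi\big),\\
b_j&=H\big([u_j]_{j'}\mid[u_j]_j,t_j,Z_N,\xi\big),\\
e_j^i&=I\big([z^i]_N,\xi\,;\,t_{j'}\mid t_j\big).
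\end{align*}
By the chain rule and (c), for fixed $m$ and each $i$,
\begin{equation}\label{eq:errors}
\sum_je_j^i\le I([z^i]_N;t_N)+H(\xi)=o(N).
\end{equation}

\begin{lemma}\label{lem:step1}
We have $a_{j'}\ge a_j+b_j-e_j^0-O(1)$.
\end{lemma}

\begin{proof}
The difference $u_j-u_{j'}=(t_{j'}-t_j)y^0$ is determined by $t_{j'}$ and $\xi$ up to an error $O(2^{-j'})$. Hence
\[
a_{j'}\ge H\big([u_j]_{j'}\mid t_{j'},Z_N,\xi\big)-O(1)
=a_j+b_j-I\big([u_j]_{j'}\,;\,t_{j'}\mid t_j,Z_N,\xi\big)-O(1).
\]
The last mutual information is at most $I([u_j]_{j'},Z_N,\xi\,;\,t_{j'}\mid t_j)$. This is at most $e_j^0+O(1)$, because $[z^0]_N$ and $t_j$ determine $[u_j]_{j'}$ and $Z_N$ up to $O(1)$ values.
\end{proof}

\begin{lemma}\label{lem:step2}
We have
\[
b_j\ge\sum_{i=1}^k\big(H(t_{j'}\mid t_j)-e_j^i\big)-km\,\Prob(G^c)-O(1).
\]
\end{lemma}

\begin{proof}
On $G$, let $\ell_1,\dots,\ell_k$ be the linear forms on $\R^d$ that vanish on $V^\perp$ and are dual to $\hat w_1,\dots,\hat w_k$. Off $G$, let them be zero. They depend only on $\xi$ and have norm $O(1)$. Put
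\[
c_i=[\ell_i(u_j)]_{j'},\qquad \mathcal C=([u_j]_j,t_j,Z_N,\xi),\qquad \mathcal D_i=(t_j,[z^i]_N,\xi).
\]
Since $[u_j]_{j'}$ and $\xi$ determine $c_1,\dots,c_k$ up to $O(1)$ values,
\begin{equation}\label{eq:coords}
b_j\ge H(c_1,\dots,c_k\mid\mathcal C)-O(1)\ge\sum_{i=1}^kH\big(c_i\mid\mathcal C,(c_l)_{l\ne i}\big)-O(1).
\end{equation}

Fix $i$. By (a) we have $x^0-x^i=tw_i$, and therefore
\begin{equation}\label{eq:move}
u_j=(x^i-t_jy^i)+(t-t_j)w_i=(x^i-t_jy^i)+(t-t_j)\hat w_i+O(2^{-j'}).
\end{equation}
The vector $x^i-t_jy^i$ is determined by $\mathcal D_i$ up to an error $O(2^{-N})$. So~\eqref{eq:move} shows that $\mathcal D_i$ determines $[u_j]_j$, and each $c_l$ with $l\ne i$, up to $O(1)$ values. The same is true of $Z_N$, since $x^0-x^i$ and $y^0-y^i$ lie in $V$. By~\eqref{eq:triangle},
\[
H\big(c_i\mid\mathcal C,(c_l)_{l\ne i}\big)\ge H(c_i\mid\mathcal D_i)-O(1).
\]

Now apply $\ell_i$ to~\eqref{eq:move}. On $G$, it shows that $c_i$ and $\mathcal D_i$ determine $t_{j'}$ up to $O(1)$ values. Off $G$, there are at most $2^m$ values of $t_{j'}$ for a given $t_j$. As $\mathbf 1_G$ is part of $\mathcal D_i$, we get
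\[
H(c_i\mid\mathcal D_i)\ge H(t_{j'}\mid\mathcal D_i)-m\,\Prob(G^c)-O(1).
\]
Finally $H(t_{j'}\mid\mathcal D_i)=H(t_{j'}\mid t_j)-e_j^i$. Insert these bounds in~\eqref{eq:coords}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:span}]
The density of $t$ being bounded, $\sum_jH(t_{j'}\mid t_j)=H(t_N)-H(t_0)\ge N-O(1)$. Sum the two lemmas over the $N/m$ values of $j$ and use~\eqref{eq:errors}. This gives
\[
a_N\ge kN-kN\,\Prob(G^c)-O(N/m)-o(N).
\]
Since $u=u_N+O(2^{-N})$, we have $H([u]_N\mid[t]_N,Z_N)\ge a_N-O(1)$. So the upper limit in the statement is at least $k-k\,\Prob(G^c)-O(1/m)$. Let $m\to\infty$, and then $\kappa\to0$. By (b), $\Prob(G^c)$ tends to $0$.
\end{proof}

\section{If the bases are independent, large intersections require large slices}\label{sec:dyn}

From now on $\beta$ and $\gamma$ are multiplicatively independent, $X=x(\Omega)$ is a $\beta$-set and $Y=y(\Omega')$ is a $\gamma$-set. The maps $y$ and $y_n$ are defined like $x$ and $x_n$, in base $\gamma$. We treat two cases at once.

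In the \emph{measure case}, we are given ergodic measures $\tilde\mu$ on $\Omega$ and $\tilde\nu$ on $\Omega'$, with images $\mu$ and $\nu$. Fix a metric for weak convergence of probability measures on $\Omega$ whose balls are convex. A word $\omega$ is \emph{$(n,\varepsilon)$-typical} if $\frac1n\sum_{i<n}\delta_{S^i\omega}$ is at distance at most $\varepsilon$ from $\tilde\mu$. Typical words of $\Omega'$ are defined likewise. We put
\[
h_X(V)=\dim\mu-\dim P_V\mu,\qquad h_Y(V)=\dim\nu-\dim P_V\nu.
\]
In the \emph{set case}, every word is declared typical, and we put $h_X=s_X$ and $h_Y=s_Y$.

Let $\mathcal Z=[1,\gamma]\times\Omega\times\Omega'$. For $\zeta=(t,\omega,\omega')\in\mathcal Z$ we write $x=x(\omega)$, $y=y(\omega')$ and $z=(x,y)$. For $n\ge0$, put
\[
n'=n'(t,n)=\lfloor\log_\gamma(t\beta^n)\rfloor,\qquad
A_n(\zeta)=\big(n',\,x_n(\omega),\,y_{n'}(\omega')\big).
\]
We call $A_n$ the \emph{address} of level $n$. It takes $2^{O(n)}$ values. For each $n$ there are at most two values of $n'$, and $\gamma^{n'}$ is comparable to $\beta^n$. By the separation property,
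\begin{equation}\label{eq:address}
A_n\text{ and }[z]_N\text{ determine each other up to }O(1)\text{ values if }N=n\log\beta+O(1).
\end{equation}

\begin{definition}
Let $V$ be a subspace. Given $t\in[1,\gamma)$ and $v,b\in\R^d$, consider the points $\zeta=(t,\omega,\omega')$ such that $\omega$ is $(n,\varepsilon)$-typical, $\omega'$ is $(n',\varepsilon)$-typical, and
\begin{equation}\label{eq:constraints}
|x-ty-v|\le\beta^{-n},\qquad\dist(y-b,V)\le\beta^{-n}.
\end{equation}
Let $M_n^\varepsilon(V)$ be the maximum over $t,v,b$ of the number of addresses $A_n$ of these points, or $1$ if there is never such a point. Put
\[
\sigma(V)=\lim_{\varepsilon\to0}\ \limsup_{n\to\infty}\frac{\log M_n^\varepsilon(V)}{n\log\beta},\qquad\sigma=\sigma(\R^d).
\]
\end{definition}

The function $V\mapsto M_n^\varepsilon(V)$ is Borel, as each set $\{V:M_n^\varepsilon(V)\ge r\}$ is a projection of a $\sigma$-compact set. Both main theorems will follow from the next statement.

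\begin{theorem}\label{thm:core}
In both cases, there is a subspace $V$ such that $\sigma\le h_X(V)+h_Y(V)-\dim V$.
\end{theorem}

The function $\sigma(\cdot)$ is nondecreasing for inclusion, and $\sigma(\{0\})=0$ by~\eqref{eq:address}. If $\sigma=0$, the subspace $\{0\}$ proves the theorem. So we assume $\sigma>0$. For the rest of the section, \emph{we fix a subspace $V$ of least dimension $k\ge1$ such that $\sigma(V)=\sigma$}. Thus
\begin{equation}\label{eq:minimal}
\sigma(W)<\sigma\quad\text{for every subspace }W\subsetneq V.
\end{equation}

Define $T:\mathcal Z\to\mathcal Z$ by the case $n=1$ of the formula
\[
T^n\zeta=\big(t\beta^n\gamma^{-n'},\,S^n\omega,\,S^{n'}\omega'\big),
\]
which then holds for all $n\ge1$. On $\log_\gamma t$ modulo $1$, the map $T$ is the rotation by the irrational number $\log_\gamma\beta$. The address $A_{j+n}$ is a function of $A_j$ and $A_n\circ T^j$. Put
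\[
F(\zeta)=(t,\ x-ty,\ P_Vy).
\]
By~\eqref{eq:shift}, for $t<\gamma$ and $n\ge0$,
\begin{equation}\label{eq:F}
F(T^n\zeta)=\Big(t\beta^n\gamma^{-n'},\ \beta^n\big((x-ty)-(x_n-ty_{n'})\big),\ \gamma^{n'}P_V(y-y_{n'})\Big).
\end{equation}

\begin{lemma}\label{lem:stationary}
There is a $T$-invariant probability measure $\Prob$ on $\mathcal Z$ under which
\begin{enumerate}
\item $\log_\gamma t$ is uniformly distributed on $[0,1]$;
\item in the measure case, the laws of $\omega$ and $\omega'$ are absolutely continuous with respect to $\tilde\mu$ and $\tilde\nu$;
\item $H(A_n\mid F)\ge\sigma n\log\beta-O(1)$ for all $n\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $r\ge1$ choose $L=L_r\ge r$ with $\log M_L^{1/r}(V)\ge(\sigma-1/r)L\log\beta$. Choose $t,v,b$ realizing $M_L^{1/r}(V)$, and one admissible point for each address. Let $\rho$ be the uniform measure on these points and put
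\[
\Prob_r=\frac1L\sum_{j<L}T^j\rho.
\]
Passing to a subsequence, assume that $\Prob_r$ converges weakly to $\Prob$. Property (1) follows from the unique ergodicity of an irrational rotation. In particular, $T$ and all the $A_n$ are continuous $\Prob$-almost everywhere, and so $\Prob$ is $T$-invariant.

In the measure case, the law of $\omega$ under $\Prob_r$ is within $1/r$ of $\tilde\mu$, so its limit is $\tilde\mu$. The map $j\mapsto n'(t,j)$ is nondecreasing and has bounded fibers. Hence the law of $\omega'$ under $\Prob_r$ is dominated, up to a measure of mass $O(1/L)$, by a constant times an average of empirical measures that are within $1/r$ of $\tilde\nu$. Its limit is therefore at most a constant times $\tilde\nu$. This proves (2).

For (3), choose a vector $f$ such that the law of $F+f$ under $\Prob$ gives no mass to the boundary of any dyadic cube. Fix $n$ and $l$, and put $Q=[F+f]_l$. Under $\rho$ the slope $t$ is constant. By~\eqref{eq:constraints} and~\eqref{eq:F}, the address $A_j$ then determines $F\circ T^j$ up to an error $O(\beta^{j-L})$. So there are $C_0$, depending only on $d$, and $J$, independent of $r$, such that
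\[
H_\rho(Q\circ T^j\mid A_j)\le C_0\qquad\text{for }0\le j\le L-J.
\]
For these $j$, inequality~\eqref{eq:triangle} gives
\[
H_\rho(A_{j+n})-H_\rho(A_j)\le H_\rho(A_n\circ T^j\mid A_j)\le H_{T^j\rho}(A_n\mid Q)+C_0.
\]
For the other $j<L$, the left-hand side is at most $O(n)$. The sum of the left-hand sides over all $j<L$ is
\[
\sum_{i<n}\big(H_\rho(A_{L+i})-H_\rho(A_i)\big)\ge n\log M_L^{1/r}(V)-O(n^2),
\]
because $A_{L+i}$ determines $A_L$ up to $O(1)$ values, by~\eqref{eq:address}. Divide by $L$ and use concavity to obtain
\[
\sigma n\log\beta\le H_{\Prob_r}(A_n\mid Q)+C_0+o(1)\qquad(r\to\infty).
\]
The variables $A_n$ and $Q$ take finitely many values and are continuous $\Prob$-almost everywhere. So $H_{\Prob}(A_n\mid Q)\ge\sigma n\log\beta-C_0$. Let $l\to\infty$ and apply the martingale convergence theorem.
\end{proof}

All probabilities now refer to $\Prob$. The next lemma is the near independence of slope and position that underlies~\cite{Wu,Au}.

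\begin{lemma}\label{lem:indep}
We have $I([t]_N;[z]_N)=o(N)$.
\end{lemma}

\begin{proof}
Let $B_n$ consist of the integers $n'(t,1),\dots,n'(t,n)$ and of the words $\omega_1\cdots\omega_n$ and $\omega'_1\cdots\omega'_{n'}$. It carries the same information as $(B_1,B_1\circ T,\dots,B_1\circ T^{n-1})$. By subadditivity, $H(B_n)/n$ converges to its infimum $h$.

Let $\tau=[\log_\gamma t]_N$. Since a rotation is an isometry, $\tau$ determines each $\tau\circ T^i$ up to two values. For every integer $K\ge1$, invariance and~\eqref{eq:triangle} yield
\[
Knh\le H(B_{Kn})\le H(\tau)+\sum_{i<K}H(B_n\circ T^{in}\mid\tau)\le N+K\big(H(B_n\mid\tau)+1\big).
\]
Letting $K\to\infty$ gives $H(B_n\mid\tau)\ge nh-1$. Hence $I(\tau;B_n)\le H(B_n)-nh+1$, which is $o(n)$ uniformly in $N$. Take $n=\lceil N/\log\beta\rceil$. Then $B_n$ determines $[z]_N$, and $\tau$ determines $[t]_N$, up to $O(1)$ values.
\end{proof}

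Let $\zeta^0,\dots,\zeta^k$ be random points of $\mathcal Z$, each of law $\Prob$, which share the value of $F$ and are conditionally independent given this value. Write $z^i=(x^i,y^i)$ for the corresponding vectors. They share $t$ and $x^i-ty^i$, and the differences $y^0-y^i$ lie in $V$.

\begin{lemma}\label{lem:basis}
Almost surely, $y^0-y^1,\dots,y^0-y^k$ is a basis of $V$.
\end{lemma}

\begin{proof}
If $y^0,\dots,y^k$ are affinely dependent, one of them lies in the affine hull of the others. By symmetry, it is enough to prove that the event $E$ that $y^0$ lies in the affine hull of $y^1,\dots,y^k$ has probability zero.

Define a random subspace $W$ as follows. On $E$, it is the span of $y^2-y^1,\dots,y^k-y^1$, a proper subspace of $V$. Off $E$, it is $V$. In both cases $y^0\in y^1+W$. Fix $\varepsilon>0$, and let $E_n$ be the event that the two words of $\zeta^0$ are $(n,\varepsilon)$-typical and $(n',\varepsilon)$-typical respectively. Then $\Prob(E_n)\to1$. This is trivial in the set case, and follows from Lemma~\ref{lem:stationary}(2) and the ergodic theorem in the measure case.

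Given $F$, $\zeta^1,\dots,\zeta^k$ and $\mathbf 1_E$, the subspace $W$ is known, and on $E_n$ the address $A_n(\zeta^0)$ has at most $M_n^\varepsilon(W)$ possible values. Revealing $\mathbf 1_E$ and $\mathbf 1_{E_n}$ costs at most two bits. So conditional independence gives
\[
H(A_n\mid F)=H\big(A_n(\zeta^0)\mid F,\zeta^1,\dots,\zeta^k\big)
\le2+\mathbb E\log M_n^\varepsilon(W)+O(n)\,\Prob(E_n^c).
\]
Divide by $n\log\beta$ and use Lemma~\ref{lem:stationary}(3). The functions $\frac1n\log M_n^\varepsilon(W)$ are uniformly bounded, so we may apply Fatou's lemma as $n\to\infty$ and dominated convergence as $\varepsilon\to0$. We find $\sigma\le\mathbb E\,\sigma(W)$. But $\sigma(W)=\sigma$ off $E$, and $\sigma(W)<\sigma$ on $E$ by~\eqref{eq:minimal}. Hence $\Prob(E)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Put $u=x-ty$ and $Z_N=([P_Vx]_N,[P_Vy]_N)$. The variables $[z]_N$ and $[t]_N$ determine $[u]_N$ up to $O(1)$ values, while $[u]_N$, $[t]_N$ and $Z_N$ are functions of $F$. Therefore
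\begin{align*}
H([x]_N\mid[P_Vx]_N)+H([y]_N\mid[P_Vy]_N)
&\ge H([z]_N\mid[t]_N,Z_N)\\
&\ge H([u]_N\mid[t]_N,Z_N)+H([z]_N\mid F)-O(1).
\end{align*}
By Lemma~\ref{lem:stationary}(3) and~\eqref{eq:address}, we have $H([z]_N\mid F)\ge\sigma N-O(1)$. By Lemmas~\ref{lem:stationary}(1), \ref{lem:indep} and~\ref{lem:basis}, Theorem~\ref{thm:span} applies to $t,z^0,\dots,z^k$. Hence
\[
\limsup_{N\to\infty}\frac1N\Big(H([x]_N\mid[P_Vx]_N)+H([y]_N\mid[P_Vy]_N)\Big)\ge k+\sigma.
\]

It remains to check that $H([x]_N\mid[P_Vx]_N)\le(h_X(V)+o(1))N$, and similarly for $y$. In the set case this follows from Lemma~\ref{lem:slices}(1). In the measure case the entropy equals $H([x]_N)-H([P_Vx]_N)+O(1)$, and we apply Lemma~\ref{lem:stationary}(2) and Fact~\ref{fact:exact}.
\end{proof}

\section{Transversality and Cobham-like theorems in $\R^d$}\label{sec:main}

\subsection{Intersections}

We prove Theorem~\ref{thm:sets} along with the following uniform estimate.

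\begin{theorem}\label{thm:uniform}
Let $C>0$. As $\delta\to0$, a $\delta$-separated set that lies within $C\delta$ of both $X$ and $tY+v$ has at most $\delta^{-\Phi(X,Y)-o(1)}$ points, uniformly in $t\in[1,\gamma)$ and $v\in\R^d$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:sets} and~\ref{thm:uniform}]
We are in the set case, where $M_n^\varepsilon$ does not depend on $\varepsilon$. Choose $n$ with $\beta^{-n}$ comparable to $\delta$. Each point of a set as in Theorem~\ref{thm:uniform} is within $C\delta$ of some $x\in X$ for which there is $y\in Y$ with $|x-ty-v|\le2C\delta$. The ball of radius $2C\delta$ about $v$ is covered by $O(1)$ balls of radius $\beta^{-n}$, and each address accounts for $O(1)$ points of the set. So the set has $O(M_n^\varepsilon(\R^d))\le\delta^{-\sigma-o(1)}$ points. Theorem~\ref{thm:core} gives $\sigma\le\Phi(X,Y)$, which proves Theorem~\ref{thm:uniform}. For any $t>0$, the set $tY$ is a $\gamma$-set with $s_{tY}=s_Y$. Hence
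\[
\dim_H\big(X\cap(tY+v)\big)\le\ubd\big(X\cap(tY+v)\big)\le\Phi(X,Y).
\]

For the converse we may assume $\Phi(X,Y)>0$. Let $W$ be a subspace, and let $s_1<s_X(W)$ and $s_2<s_Y(W)$ be such that $s=s_1+s_2-\dim W$ is positive. There are slices $X\cap(W+a)$ and $Y\cap(W+b)$ which, for all small $\delta$, contain $\delta$-separated sets of at least $\delta^{-s_1}$ and $\delta^{-s_2}$ points. The differences $x-y$ of these points lie in a bounded part of $W+a-b$. By the pigeonhole principle, there is $v_\delta$ such that at least a constant times $\delta^{-s}$ pairs satisfy $|x-y-v_\delta|\le\delta$. Each $x$ occurs in $O(1)$ of these pairs. So $X$ has a $\delta$-separated subset of size at least a constant times $\delta^{-s}$, within $\delta$ of $Y+v_\delta$.

By the first paragraph, this shows that $\sigma\ge s$. Thus $\sigma=\Phi(X,Y)$, and the subspace of Theorem~\ref{thm:core} attains the supremum. Moreover, for any $s'<s$, Lemmas~\ref{lem:furst} and~\ref{lem:zoom} provide a set of Hausdorff dimension at least $s'$ that is covered by finitely many translates of $\lambda X$, and also by finitely many translates of $\lambda'Y$. One of the pairwise intersections has dimension at least $s'$, and it is homothetic to some $X\cap(tY+v)$.
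\end{proof}

\begin{corollary}\label{cor:smooth}
If $f$ is a $C^1$ diffeomorphism of $\R^d$, then
\[
\ubd\big(X\cap f(Y)\big)\le\sup_{y\in Y}\Phi\big(X,Df(y)Y\big).
\]
\end{corollary}

\begin{proof}
Let $0<s'<\ubd(X\cap f(Y))$. Lemma~\ref{lem:furst} gives finite sets $E_i\subset X\cap f(Y)$ with a zoom $K$ at scales $r_i\to0$ such that $\dim_HK\ge s'$. We may assume that the $E_i$ converge to a point $f(y)$. Then $E_i$ lies within $o(r_i)$ of a translate of the $\gamma$-set $Df(y)Y$. By Lemma~\ref{lem:zoom} and Theorem~\ref{thm:sets}, $s'\le\Phi(X,Df(y)Y)$.
\end{proof}

\begin{example}
Let $X$ be the Sierpi\'nski triangle, a $2$-set, and let $Y$ be the Sierpi\'nski carpet, a $3$-set. A line contributes at most $1$ to $\Phi$. So every $C^1$-diffeomorphic image of the carpet meets the triangle in dimension at most
\[
\frac{\log3}{\log2}+\frac{\log8}{\log3}-2=1.477\ldots,
\]
and homothetic copies come arbitrarily close to this value. If $Y$ is instead the triadic Cantor set placed on a side of the triangle, then $\Phi(X,Y)=\log2/\log3$. This value is attained by a line, and neither by $\{0\}$ nor by $\R^2$.
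\end{example}

\subsection{Convolutions}

\begin{proof}[Proof of Theorem~\ref{thm:measures}]
The reflection of $\nu$ is again a $\gamma$-measure, so it is enough to study the law $\theta$ of $x-y$ under $\tilde\mu\times\tilde\nu$. Put
\[
\Delta=\inf_V\big(\dim V+\dim P_V\mu+\dim P_V\nu\big).
\]

Fix $V$ and $\eta>0$. By Fact~\ref{fact:exact} and Egorov's theorem, there is a compact set $E$ with $\mu(E)>1-\eta$ and $\ubd P_VE\le\dim P_V\mu+\eta$. There is a similar set $E'$ for $\nu$. Then $\theta(E-E')>1-2\eta$ and
\[
\ubd(E-E')\le\dim V+\dim P_V\mu+\dim P_V\nu+2\eta.
\]
It follows that the upper local dimension of $\theta$ is almost everywhere at most $\Delta$.

For the lower bound we use the measure case of Section~\ref{sec:dyn}. Fix $\eta>0$ and choose $\varepsilon$ such that $M_n^\varepsilon(\R^d)\le\beta^{n(\sigma+\eta)}$ for all large $n$. By the ergodic theorem and Fact~\ref{fact:exact}, there are $n_0$ and $\Omega_0\subset\Omega$ with $\tilde\mu(\Omega_0)>1-\eta$ such that, for $n\ge n_0$, each $\omega\in\Omega_0$ is $(n,\varepsilon)$-typical and satisfies
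\[
\tilde\mu\{\alpha\in\Omega:x_n(\alpha)=x_n(\omega)\}\le\beta^{-n(\dim\mu-\eta)}.
\]
Choose $\Omega_0'\subset\Omega'$ in the same way. Take $t=1$ and $n$ large. For every $v$, the pairs of $\Omega_0\times\Omega_0'$ with $|x-y-v|\le\beta^{-n}$ have at most $M_n^\varepsilon(\R^d)$ addresses. Their total measure is therefore
\[
O\big(\beta^{-n(\dim\mu+\dim\nu-\sigma-3\eta)}\big).
\]
By the mass distribution principle, a Borel set of Hausdorff dimension less than $\dim\mu+\dim\nu-\sigma-3\eta$ has $\theta$-measure at most $2\eta$. Letting $\eta\to0$, we see that the lower local dimension of $\theta$ is almost everywhere at least $\dim\mu+\dim\nu-\sigma$.

For the subspace $V$ of Theorem~\ref{thm:core}, we have
\[
\dim\mu+\dim\nu-\sigma\ge\dim V+\dim P_V\mu+\dim P_V\nu\ge\Delta.
\]
So all these numbers are equal, and $\theta$ is exact dimensional of dimension $\Delta$.
\end{proof}

\subsection{Link with Cobham's theorem}

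The theorem of~\cite{CLR,CH} says that a set described in two independent bases is made of flat pieces. Our first corollary finds a flat piece under a much weaker hypothesis, namely that two sets share a part of full dimension.

\begin{corollary}\label{cor:cobham}
Let $X$ be a $\beta$-set with $\dim_HX>0$ and let $Y$ be a $\gamma$-set. Assume that
\[
\sup_{t>0,\ v\in\R^d}\dim_H\big(X\cap(tY+v)\big)=\dim_HX.
\]
Then there is a subspace $V\ne\{0\}$ such that $s_X(V)=\dim_HX$ and $Y$ contains a nonempty relatively open subset of a translate of $V$.

In particular, if $Y$ contains no line segment, the supremum is smaller than $\dim_HX$. A set that is both a $\beta$-set and a $\gamma$-set has an integer dimension $k$ and contains a $k$-dimensional ball.
\end{corollary}

\begin{proof}
Let $V$ attain $\Phi(X,Y)=\dim_HX$. Since $s_X(V)\le\dim_HX$ and $s_Y(V)\le\dim V$, both are equalities. In particular $V\ne\{0\}$, and Lemma~\ref{lem:slices}(2) applies to $Y$. If $X=Y$, then $\dim_HX=s_X(V)=\dim V$.
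\end{proof}

We turn to integer vectors. For $d=1$, estimates of the following kind are due to Glasscock, Moreira and Richter~\cite{GMR}. Let $\mathcal A\subset\N^d$ be nonempty and $p$-recognizable. Take a trim automaton that accepts the base $p$ expansions of its elements, read from the most significant digit and with any number of leading zeroes. The labels of the infinite paths of this automaton define a $p$-set $X_{\mathcal A}$.

\begin{corollary}\label{cor:integers}
Let $p,q\ge2$ be multiplicatively independent integers. Let $\mathcal A,\mathcal B\subset\N^d$ be nonempty sets that are $p$-recognizable and $q$-recognizable respectively. As $R\to\infty$,
\[
\#\big(\mathcal A\cap\mathcal B\cap[0,R]^d\big)\le R^{\Phi(X_{\mathcal A},X_{\mathcal B})+o(1)}.
\]
\end{corollary}

\begin{proof}
Let $p^{n-1}\le R<p^n$, and choose $l$ such that $t=q^l/p^n$ lies in $[1,q)$. In a finite automaton, a long path can be continued forever once a bounded number of its last edges are removed. So if $a\in\mathcal A\cap\mathcal B\cap[0,R]^d$, then $p^{-n}a$ is within $O(p^{-n})$ of $X_{\mathcal A}$, and $p^{-n}a=tq^{-l}a$ is within $O(p^{-n})$ of $tX_{\mathcal B}$. These points are $p^{-n}$-separated, and Theorem~\ref{thm:uniform} applies.
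\end{proof}

\begin{example}
For a prime $p$, put $d_p=\log\big(p(p+1)/2\big)/\log p$, and note that $d_p>3/2$. By Lucas' theorem, $p$ does not divide $\binom mn$ exactly when no base $p$ digit of $n$ exceeds the corresponding digit of $m$. These pairs are recognized by an automaton with one state, and the associated $p$-set has dimension $d_p$. Lines contribute at most $1$ to $\Phi$. So, for distinct primes $p$ and $q$,
\[
\#\Big\{(m,n):0\le n\le m\le R,\ \gcd\big(\tbinom mn,pq\big)=1\Big\}\le R^{\,d_p+d_q-2+o(1)}.
\]
\end{example}

\section{Further work}

Theorem~\ref{thm:sets} determines the largest intersections. It gives no lower bound for a prescribed pair $(t,v)$. In particular, we do not know whether the exponent in the last example is attained.

The formula for $\Phi$ involves all real subspaces. For invariant subsets of tori, it is natural to ask whether rational subspaces suffice. Shmerkin's bound for the irrational slices of planar carpets~\cite{Sh} points in this direction.

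Finally, we have only considered homotheties whose ratios are powers of one number, under a separation property. When the maps involve rotations of infinite order, as for the Rauzy fractal, the subspace spanned by an intersection turns during the magnification, and the choice of a fixed $V$ in Section~\ref{sec:dyn} is no longer available. When the ratios are incommensurable, the slope no longer follows a rotation and its law may be singular. Theorem~\ref{thm:span} does not depend on the dynamics and may be of use in both situations.

\end{document}
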